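# Symplectic forms in every positive subspace

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that on a minimal closed symplectic four-manifold, every maximal positive-definite subspace of the second cohomology contains a symplectic class from each deformation class, and that deformations between such forms can be confined to the subspace. This extends to all values of $b_2^+$ theorems of Li–Liu and McDuff for $b_2^+=1$. In fact the symplectic cone contains a convex cone which reaches the light cone in every negative direction, and the adjunction formula gives the minimal genus of large multiples of its integral classes. We also show that every symplectic four-manifold which is not rational or ruled can be deformed so that a single ball fills as much of its volume as one wishes.

## 1. Introduction

The symplectic Thom conjecture, proved by Ozsváth and Szabó [23], computes the minimal genus of a homology class as soon as a connected symplectic surface is found in it. Donaldson [5] found such surfaces in all large multiples of an integral symplectic class. To use these theorems together, one has to know which cohomology classes are symplectic.

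When $b_2^+=1$ this is well understood. Seiberg–Witten wall-crossing supplies many holomorphic curves, along which a symplectic form can be inflated [11]. In this way Biran [3] solved the ball packing problem, McDuff [19] turned deformations into isotopies, and Li and Liu [15] showed that on a minimal manifold every class of positive square is symplectic. When $b_2^+>1$, only finitely many classes have nonzero Gromov invariants [29], and this method stops. There are results for special manifolds, such as torus bundles over tori [9], products $S^1\times M$ [8], and blow-ups of tori and $K3$ surfaces [13], [7]. One can also inflate by a bounded amount along a given surface of negative square [16]. See [14] for a survey. Our aim is to prove versions of the three theorems for $b_2^+=1$ which hold for every value of $b_2^+$.

Throughout, $X$ is a closed, connected, oriented four-manifold, and symplectic forms induce its orientation. We call $X$ *minimal* if it contains no smoothly embedded sphere of square $-1$. Two symplectic forms are *deformation equivalent* if a path of symplectic forms joins them.

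THEOREM 1.1. *Let $X$ be minimal, and let $H^+\subset H^2(X;\mathbb R)$ be any maximal positive-definite subspace.*

(a) *Every symplectic form on $X$ is deformation equivalent to one whose class lies in $H^+$.*

(b) *If two symplectic forms with classes in $H^+$ are deformation equivalent, then they are joined by a path of symplectic forms whose classes all lie in $H^+$.*

When $b_2^+=1$, the subspace $H^+$ is a line. Then (a) is the theorem of Li and Liu for minimal manifolds. After rescaling, (b) says that cohomologous, deformation equivalent forms are isotopic. Our proof uses no gauge theory.

COROLLARY 1.2. *For every Riemannian metric on a minimal symplectic four-manifold, some self-dual harmonic form is cohomologous to a symplectic form.*

Part (a) is the case $\gamma=0$ of a sharper statement. We identify $H_2(X;\mathbb R)$ with $H^2(X;\mathbb R)$. A *splitting* is an orthogonal decomposition $H^2(X;\mathbb R)=H^+\oplus H^-$ into a positive-definite and a negative-definite subspace. On each summand we write $|x|=\sqrt{|x\cdot x|}$, and $S(H^\pm)$ denotes the unit sphere.

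THEOREM 1.3. *Let $(X,\omega)$ be a minimal symplectic four-manifold. There is an open convex cone $T\subset H^2(X;\mathbb R)$ containing $[\omega]$, all of whose classes are represented by symplectic forms deformation equivalent to $\omega$, with the following properties for every splitting.*

(a) *For each $\gamma\in H^-$ and each $r>|\gamma|$, there is $\alpha\in H^+$ with $|\alpha|<r$ and $\alpha+\gamma\in T$.*

(b) *There is a distance non-increasing map $f\colon S(H^-)\to S(H^+)$ such that the rays of square zero in the closure of $T$ are exactly those spanned by $f(\gamma)+\gamma$, for $\gamma\in S(H^-)$.*

The bound in (a) is optimal, since a symplectic class must have $|\alpha|>|\gamma|$. Every negative-definite subspace lies in some $H^-$, so (a) shows that the periods of a symplectic form on such a subspace can be prescribed at will. For the minimal genus problem, the theorem gives the following. Here $K$ is the canonical class of $\omega$.

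COROLLARY 1.4. *If $A$ is an integral class in $T$, then for all large $k$ the minimal genus of a connected embedded surface in the class $kA$ is*
$$1+\tfrac12\left(k^2A\cdot A+kK\cdot A\right).$$
*Such classes $A$ occur in every rational maximal positive-definite subspace, and in directions arbitrarily close to each of the null rays in Theorem* 1.3(b).

*Proof.* By [5], for large $k$ the class $kA$ contains a connected surface which is symplectic for a form deformation equivalent to $\omega$. The adjunction formula gives its genus, and this genus is minimal by [23]. The last sentence follows from Theorem 1.3, because $T$ is open. □

Let $B(a)$ be the closed standard four-ball of capacity $a$, so that the square of its symplectic form has integral $a^2$.

THEOREM 1.5. *Let $(X,\omega)$ be a symplectic four-manifold, not necessarily minimal, which is not rational or ruled. Let $a_1,\dots,a_k$ be positive numbers with $\sum a_i^2<1$. Then there is a symplectic form $\omega'$ deformation equivalent to $\omega$, with $\int_X\omega'\wedge\omega'=1$, such that $B(a_1)\sqcup\dots\sqcup B(a_k)$ embeds symplectically in $(X,\omega')$.*

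The proofs replace holomorphic curves by closed positive currents. Let $J$ be an almost complex structure compatible with a symplectic form $\omega$, and let $\mathcal G\to X$ be the bundle of complex lines in $TX$. We identify a line $\xi$ with its unit bivector $e\wedge Je$. A *positive cycle* is a finite positive measure $V$ on $\mathcal G$ such that
$$\int d\eta(\xi)\,dV(\xi)=0$$
for every smooth one-form $\eta$. Its class $[V]$ is defined by $[V]\cdot[\sigma]=\int\sigma(\xi)\,dV$ for closed two-forms $\sigma$. In particular, $[V]\cdot[\omega]$ is the total mass of $V$.

By an *irreducible curve* we mean the image of a somewhere injective $J$-holomorphic map from a closed connected Riemann surface. The area measure of such a curve $D$, lifted to its tangent lines, is a positive cycle $V_D$ in the class $[D]$.

THEOREM 1.6. *Every positive cycle can be written as a countable sum*
$$V=V_0+\sum_D m_DV_D,\qquad m_D>0,$$
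*where the $D$ are distinct irreducible curves and $V_0$ is a positive cycle with $[V_0]\cdot[V_0]\ge0$ and $[V_0]\cdot[D]\geq 0$ for every $D$ in the sum.*

*Remark* 1.7. The duality between symplectic forms and positive cycles is due to Sullivan [27], and currents underlie the description of the Kähler cone by Buchdahl [4] and Lamari [12]. For integrable $J$, Theorem 1.6 is a standard consequence of Siu's decomposition [26]. Almost complex versions of that decomposition are studied in [6] and [28]. The closest recent work is OpenAI's preprint [22] on Donaldson's tamed-to-compatible conjecture. As we understand it, the plan of Sections 4 and 5, which is to regularize an intersection number and then split a current by its density, is the plan used there. We claim no priority for Theorem 1.6. We prove it in full and use no result of [22]. Our contribution is Theorems 1.1, 1.3 and 1.5.

*Remark* 1.8. These results fall short of determining the symplectic cone, or the minimal genus function, when $b_2^+>1$: the class $\alpha$ is not specified. Similarly, Theorem 1.5 changes the class of $\omega$. We show in Section 6 that the map $f$ cannot in general be made constant.

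In Section 2 we study the cone of classes taming a generic $J$, assuming Theorem 1.6. In Section 3 we deduce Theorems 1.1, 1.3 and 1.5. Section 4 contains an inequality for the intersection number of two positive cycles, and in Section 5 we use it to prove Theorem 1.6. Section 6 gives examples.

## 2. The taming cone

A two-form *tames* $J$ if it is positive on every complex line. The closed forms taming $J$ are symplectic, and they form an open convex cone. Let $T_J\subset H^2(X;\mathbb R)$ be the open convex cone of their classes. We begin with a form of Sullivan's criterion.

LEMMA 2.1. *Let $\mathcal K\subset H^2(X;\mathbb R)$ be a nonempty convex set disjoint from $T_J$. Then there is a nonzero positive cycle $V$ with $[V]\cdot A\le0$ for all $A\in\mathcal K$.*

*Proof.* Regard two-forms as continuous functions on $\mathcal G$. The closed forms with class in $\mathcal K$ make up a convex set which misses the open cone of strictly positive functions. By the Hahn–Banach and Riesz theorems, there is a nonzero positive measure $V$ on $\mathcal G$ which is nonpositive on this set. The set is invariant under adding exact forms, so $V$ annihilates exact forms. □

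Call $J$ *clean* if every irreducible curve of negative square is an embedded sphere of square $-1$.

LEMMA 2.2. (a) *Let $J_0$ be compatible with $\omega$, and let $S$ be a possibly empty union of disjoint embedded $J_0$-holomorphic spheres of square $-1$. Then there is a clean $\omega$-compatible $J$ which agrees with $J_0$ along $S$.*

(b) *For every smooth path $\omega_t$ of symplectic forms, there is a smooth path of clean $\omega_t$-compatible structures $J_t$.*

*Proof.* A somewhere injective curve of genus $g$ in a class $D$ has index $2(g-1-K\cdot D)$. We use the standard transversality theorems [30, §2.1]. For a generic compatible $J$ which agrees with $J_0$ along $S$, every curve with an injective point outside $S$ has index at least $0$. For a generic path $J_t$, every somewhere injective curve has index at least $-1$, and hence at least $0$, since the index is even.

So, apart from the components of $S$, all irreducible curves satisfy $K\cdot D\le g-1$. The adjunction formula [21, Appendix E] reads
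$$D\cdot D+K\cdot D=2g-2+2\delta,$$
where $\delta\ge0$, with $\delta=0$ only for embedded curves. Hence $D\cdot D\ge g-1+2\delta$. If $D\cdot D<0$, this forces $g=\delta=0$ and $D\cdot D=-1$. □

The next proposition is the main step.

PROPOSITION 2.3. *Let $J$ be compatible with a symplectic form $\omega$, and suppose that the set $\mathcal E$ of classes of irreducible curves of negative square is finite. Fix a splitting with $\mathcal E\subset H^-$. Let $\gamma\in H^-$ satisfy $\gamma\cdot E>0$ for all $E\in\mathcal E$, and let $r>|\gamma|$. Then $\alpha+\gamma\in T_J$ for some $\alpha\in H^+$ with $|\alpha|<r$.*

*Proof.* Suppose not, and apply Lemma 2.1 to
$$\mathcal K=\{\alpha+\gamma \mid \alpha\in H^+,\ |\alpha|<r\}.$$
We obtain a nonzero positive cycle $V$. Writing $[V]^+$ for the component of its class in $H^+$, we have
$$r\,\big|[V]^+\big|+[V]\cdot\gamma\le0. \tag{1}$$

Decompose $V$ by Theorem 1.6. The corresponding series of classes converges absolutely, because the norm of $[D]$ is bounded by a constant times the area of $D$. Set
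$$P=[V_0]+\sum_{D\cdot D\ge0}m_D[D].$$
Distinct irreducible curves intersect nonnegatively [21, Appendix E]. Together with Theorem 1.6, this shows that every product of two terms of this sum is nonnegative. Thus
$$[V]=P+\sum_{E\in\mathcal E}m_EE,\qquad P\cdot P\ge0,\qquad m_E\ge0.$$

Write $P=P^++P^-$ according to the splitting. Then $[V]^+=P^+$ and $|P^-|\le|P^+|$, so $P\cdot\gamma\ge-|P^+|\,|\gamma|$. Inequality (1) now gives
$$(r-|\gamma|)\,|P^+|+\sum_{E\in\mathcal E}m_E\,(\gamma\cdot E)\le0.$$
Hence $P^+=0$ and all $m_E=0$. Then $P^-=0$ as well, so $[V]=0$. This is impossible, since $[V]\cdot[\omega]$ is the mass of $V$. □

## 3. Proofs of Theorems 1.1, 1.3 and 1.5

If $X$ is minimal and $J$ is clean, then $\mathcal E$ is empty. Proposition 2.3 then applies to every splitting and every $\gamma$.

*Proof of Theorem* 1.3. Choose a clean $\omega$-compatible $J$, and let $T=T_J$. Every closed form taming $J$ is joined to $\omega$ by a segment of such forms, so it is deformation equivalent to $\omega$. Part (a) is Proposition 2.3.

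For part (b), let $\gamma\in S(H^-)$, and apply (a) with $r$ decreasing to $1$. The resulting classes $\alpha$ satisfy $1<|\alpha|<r$. A subsequence therefore converges to some $\alpha\in S(H^+)$, and $\alpha+\gamma\in\overline T$.

Now suppose that $\alpha+\gamma$ and $\alpha'+\gamma'$ both lie in $\overline T$, with $\alpha,\alpha'\in S(H^+)$ and $\gamma,\gamma'\in S(H^-)$. Their sum lies in $\overline T$, so it has nonnegative square. That is, $|\alpha+\alpha'|\ge|\gamma+\gamma'|$. By the parallelogram law,
$$|\alpha-\alpha'|\le|\gamma-\gamma'|.$$
So $\alpha=f(\gamma)$ is determined by $\gamma$, and $f$ does not increase distances. □

This last step is the familiar correspondence between monotone sets and contractions; compare [31].

*Proof of Theorem* 1.1. Part (a) is Theorem 1.3(a) with $\gamma=0$.

For part (b), let $\omega_t$, $t\in[0,1]$, be a smooth path of symplectic forms with $[\omega_0],[\omega_1]\in H^+$. Choose a path $J_t$ as in Lemma 2.2(b). By Proposition 2.3 with $\gamma=0$, for each $t$ there is a closed form $\sigma_t$ which tames $J_t$ and has class in $H^+$. We take $\sigma_0=\omega_0$ and $\sigma_1=\omega_1$.

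Each $\sigma_t$ tames $J_s$ for all $s$ in a neighborhood $I_t$ of $t$. Shrink these neighborhoods so that only $I_0$ contains $0$ and only $I_1$ contains $1$. Choose a finite subcover $\{I_{t_j}\}$ and a subordinate partition of unity $\{\phi_j\}$. Then
$$\omega_s'=\sum_j\phi_j(s)\,\sigma_{t_j}$$
is closed, tames $J_s$, and has class in $H^+$. This is the required path from $\omega_0$ to $\omega_1$. □

For Theorem 1.5 we need two standard facts. Let $(\widetilde X,\widetilde\omega)$ be the blow-up of $(X,\omega)$ along $k$ small disjoint balls. Denote its exceptional spheres by $S_i$ and their classes by $E_i$.

The first fact is due to McDuff [18] (see also [30]): *if $(X,\omega)$ is not rational or ruled, then any two distinct classes represented by embedded symplectic spheres of square $-1$ in $\widetilde X$ are orthogonal.*

The second is symplectic blowing down, carried out in a one-parameter family [20], [19]: *let $\widetilde\omega_t$ be a smooth path of symplectic forms, starting at $\widetilde\omega$, for which each $S_i$ is symplectic, of area $a_i(t)$. Then there is a path of symplectic forms $\omega_t$ on $X$, starting at $\omega$, such that*
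$$[\widetilde\omega_t]=[\omega_t]-\sum_i a_i(t)E_i$$
*and $\bigsqcup_i B(a_i(t))$ embeds symplectically in $(X,\omega_t)$.*

*Proof of Theorem* 1.5. By Lemma 2.2(a), there is a clean $\widetilde\omega$-compatible $J$ for which the $S_i$ are holomorphic. By the first fact, the elements of $\mathcal E$ are pairwise orthogonal classes of square $-1$. So
$$\mathcal E=\{E_1,\dots,E_k,D_1,\dots,D_\ell\},$$
where the $D_j$ lie in $H^2(X;\mathbb R)$, and $\mathcal E$ spans a negative-definite subspace. Choose a splitting of $H^2(\widetilde X;\mathbb R)$ with $\mathcal E\subset H^-$. Then $H^+\subset H^2(X;\mathbb R)$.

Pick $\epsilon>0$ with $\sum a_i^2+\ell\epsilon^2<1$, and let
$$\gamma=-\sum_i a_iE_i-\epsilon\sum_jD_j.$$
This class is positive on $\mathcal E$, and $|\gamma|<1$. Proposition 2.3, with $r=1$, gives a closed form $\sigma$ taming $J$ in a class $\alpha+\gamma$ with $|\alpha|<1$.

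The forms $(1-t)\widetilde\omega+t\sigma$ all tame $J$, so the $S_i$ are symplectic for all of them. The second fact now gives a form $\omega_1$ on $X$, deformation equivalent to $\omega$, such that $\bigsqcup B(a_i)$ embeds in $(X,\omega_1)$. Its class is $\alpha-\epsilon\sum D_j$, whose square is less than $1$. Rescale $\omega_1$ so that its square is $1$. This only enlarges the balls. □

It remains to prove Theorem 1.6.

## 4. An intersection inequality

Fix $\omega$ and a compatible $J$. Let $g=\omega(\cdot,J\cdot)$, with Levi-Civita connection $\nabla$ and distance function $d$. For nearby points $x$ and $y$, let $\Pi\colon T_yX\to T_xX$ be parallel transport along the short geodesic between them.

Given a positive cycle $V$, let $\mu$ be its push-forward to $X$. We write points of $\mathcal G$ as $(x,\xi)$ or $(y,\xi')$. For a vector field $U$ and a line $\xi=e\wedge Je$, put
$$\operatorname{div}_\xi U=g(\nabla_eU,e)+g(\nabla_{Je}U,Je).$$

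LEMMA 4.1. *A positive cycle is a stationary varifold. That is, $\int\operatorname{div}_\xi U\,dV=0$ for every smooth vector field $U$.*

*Proof.* Since $\omega$ is closed, $d\iota_U\omega$ is the Lie derivative of $\omega$ along $U$. Hence
$$(d\iota_U\omega)(e,Je)=(\nabla_U\omega)(e,Je)+\omega(\nabla_eU,Je)+\omega(e,\nabla_{Je}U).$$
The last two terms add up to $\operatorname{div}_\xi U$. The first is $g((\nabla_UJ)e,Je)$. It vanishes because $\nabla_UJ$ is skew-symmetric and anticommutes with $J$, which makes $J\nabla_UJ$ skew-symmetric. Now integrate against $V$. □

The monotonicity formula for stationary varifolds ([1, §5], [25, §40]) therefore applies. It gives $r_0>0$ and a constant $C_V$ with the following properties, for all $x\in X$. First,
$$\mu(B_r(x))\le C_Vr^2\qquad\text{for } r\le r_0. \tag{2}$$
Second, the *density*
$$\Theta_V(x)=\lim_{r\to0}\frac{\mu(B_r(x))}{\pi r^2}$$
exists. Third, let $d_x=d(x,\cdot)$, and let $\nabla^\perp d_x$ be the component of its gradient normal to $\xi'$. Then
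$$h_r(x):=\int_{0<d_x(y)<r}\frac{|\nabla^\perp d_x|^2}{d_x^2}\,dV(y,\xi')\le C_V\qquad\text{for } r\le r_0. \tag{3}$$
In particular, $h_r(x)$ decreases to $0$ as $r\to0$.

PROPOSITION 4.2. *There are constants $c,C>0$, depending only on $\omega$ and $J$, such that for all positive cycles $V$, $V'$ and all sufficiently small $r$,*
$$[V]\cdot[V']\ \ge\ \frac{c}{r^4}\iint_{d(x,y)<r}|\xi-\Pi\xi'|^2\,dV\,dV'\ -\ \frac{C}{r^2}\int_X\mu'(B_{2r}(x))\,d\mu(x).$$

*Proof.* We compute the intersection number with a Thom form of the diagonal.

On the total space of $TX$, let $z$ be the tautological section and let $\theta=\nabla z$. Choose a smooth function $\rho\ge0$, supported in $[0,1)$ and positive on $[0,\frac14]$, with $\int_{\mathbb R^4}\rho(|z|^2)\,dz=1$. The construction of Mathai and Quillen [17] works with any radial profile in place of the Gaussian [2, §1.6]. It gives a closed Thom form
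$$\tau=\rho(|z|^2)\,\theta^1\wedge\theta^2\wedge\theta^3\wedge\theta^4+\rho_1(|z|^2)\,Q_1+\rho_2(|z|^2)\,Q_2.$$
Here $Q_1$ is quadratic in $\theta$ and linear in the curvature, and $Q_2$ is the Pfaffian of the curvature. The functions $\rho_1$ and $\rho_2$ are constant multiples of successive antiderivatives of $\rho$, and they vanish on $[1,\infty)$. What matters is that no term is cubic in $\theta$.

For small $s$, pull $\tau$ back by the map $(x,y)\mapsto s^{-1}\exp_x^{-1}y$, and extend by zero. This gives a closed form $\tau_s$ on $X\times X$, supported where $d<s$. For transverse oriented surfaces $F$ and $F'$, the integral of $\tau_s$ over $F\times F'$ is $F\cdot F'$. The product of $V$ and $V'$ is a closed current in the class $[V]\times[V']$, so
$$[V]\cdot[V']=\iint\tau_s(\xi\wedge\xi')\,dV(x,\xi)\,dV'(y,\xi'). \tag{4}$$

By the usual Jacobi field estimates, the covariant derivative of $\exp_x^{-1}y$ sends $(u,v)\in T_xX\oplus T_yX$ to $-u+\Pi v$, up to an error of relative size $O(d^2)$. Thus, on the support of $\tau_s$,
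$$\tau_s(\xi\wedge\xi')=s^{-4}\rho(d^2/s^2)\,\mathrm{vol}(\xi\wedge\Pi\xi')+O(s^{-2}). \tag{5}$$

Let $\eta=\Pi\xi'$. The self-dual and anti-self-dual parts of a unit simple bivector both have squared norm $\frac12$. Therefore
$$\mathrm{vol}(\xi\wedge\eta)=\langle\xi^+,\eta^+\rangle-\langle\xi^-,\eta^-\rangle=\tfrac12|\xi-\eta|^2-|\xi^+-\eta^+|^2.$$
Using the metric to identify forms with bivectors, we have $\xi^+=\frac12\omega_x$ and $\eta^+=\frac12\Pi\omega_y$. So $|\xi^+-\eta^+|=O(d)$, and
$$\mathrm{vol}(\xi\wedge\Pi\xi')\ge\tfrac12|\xi-\Pi\xi'|^2-O(d^2). \tag{6}$$

Take $s=2r$. Then $\rho(d^2/s^2)$ is bounded below by a positive constant where $d<r$. Substituting (5) and (6) in (4) proves the proposition. □

COROLLARY 4.3. (a) *For a positive cycle $V$, the quantity*
$$\mathcal A_r=\frac1{r^4}\iint_{d(x,y)<r}|\xi-\Pi\xi'|^2\,dV\,dV$$
*remains bounded as $r\to0$.*

(b) *If $V$ and $V'$ are positive cycles and $\Theta_{V'}$ vanishes $\mu$-almost everywhere, then $[V]\cdot[V']\ge0$.*

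*Proof.* For (a), take $V'=V$ in the proposition and use (2). For (b), discard the first term on the right. The second tends to zero, by (2) and dominated convergence. □

## 5. Level sets of the density

Fix a positive cycle $V$, and write $\Theta=\Theta_V$. The purpose of this section is to show that $V$ can be cut along the level sets of $\Theta$ without creating any boundary. From now on, constants may depend on $V$.

Choose a smooth non-increasing function $\chi\ge0$ on $[0,\infty)$, constant near $0$ and supported in $[0,1)$, with $\pi\int_0^\infty\chi=1$. For small $r$, define
$$\Theta_r(x)=\frac1{r^2}\int_X\chi\!\left(\frac{d(x,y)^2}{r^2}\right)d\mu(y).$$
These functions are smooth, and they are uniformly bounded by (2). Since
$$\Theta_r(x)=-\frac1{r^2}\int_0^1\chi'(t)\,\mu\big(B_{r\sqrt t}(x)\big)\,dt,$$
they converge pointwise to $\Theta$.

LEMMA 5.1. *Let $|d\Theta_r|_\xi$ denote the norm of the restriction of $d\Theta_r$ to the line $\xi$. Then*
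$$\lim_{r\to0}\int|d\Theta_r|_\xi\,dV(x,\xi)=0.$$

*Proof.* Fix $(x,\xi)\in\mathcal G$ and a unit vector $e\in\xi$. Extend $e$ to a vector field $U$ on $B_r(x)$ by parallel transport along radial geodesics. Then $|\nabla U|\le Cr$. Let $\varphi(y)=\chi(d(x,y)^2/r^2)$.

By the first variation of arc length, the derivative of $d(x,y)^2$ in $x$ along $e$ is the negative of its derivative in $y$ along $U(y)$. Hence
$$d\Theta_r(e)=-\frac1{r^2}\int d\varphi(U)\,dV(y,\xi').$$
Split $U=U^\top+U^\perp$ into its parts tangent and normal to $\xi'$. Lemma 4.1, applied to $\varphi U$, gives
$$\int\Big(d\varphi(U^\top)+\varphi\operatorname{div}_{\xi'}U\Big)\,dV=0.$$
Therefore
$$d\Theta_r(e)=-\frac1{r^2}\int d\varphi(U^\perp)\,dV+\frac1{r^2}\int\varphi\operatorname{div}_{\xi'}U\,dV. \tag{7}$$

The last term is $O(r)$, by (2). For the first term, $e\wedge\xi=0$ implies
$$|U^\perp|=|e\wedge\Pi\xi'|\le|\xi-\Pi\xi'|.$$
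Also, $\varphi$ is radial and constant near $x$, and $|d\varphi|\le C/r$. So (7) gives
$$|d\Theta_r|_\xi\le\frac C{r^3}\int_{0<d_x(y)<r}|\nabla^\perp d_x|\;|\xi-\Pi\xi'|\,dV(y,\xi')+Cr.$$

Integrate over $(x,\xi)$ and apply the Cauchy–Schwarz inequality. Since $r^{-2}\le d_x^{-2}$ on the domain of integration, we get
$$\int|d\Theta_r|_\xi\,dV\le C\,\mathcal A_r^{1/2}\left(\int_Xh_r\,d\mu\right)^{1/2}+Cr.$$
The factor $\mathcal A_r$ is bounded, by Corollary 4.3(a). The integral of $h_r$ tends to zero, by (3) and dominated convergence. □

PROPOSITION 5.2. *The measures*
$$V_0=\mathbf 1_{\{\Theta=0\}}\,V\qquad\text{and}\qquad W_t=\Theta^{-1}\,\mathbf 1_{\{\Theta>t\}}\,V\quad(t>0)$$
*are positive cycles.*

*Proof.* Let $F$ be a smooth function on $\mathbb R$, and let $\eta$ be a one-form. Since $V$ is a cycle, it annihilates $d(F(\Theta_r)\eta)$:
$$\int F(\Theta_r)\,d\eta(\xi)\,dV+\int F'(\Theta_r)\,(d\Theta_r\wedge\eta)(\xi)\,dV=0.$$
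The second integral tends to zero, by Lemma 5.1. Hence
$$\int F(\Theta)\,d\eta(\xi)\,dV=0.$$
This identity survives bounded pointwise limits in $F$. The functions of $\Theta$ which define $V_0$ and $W_t$ are such limits. □

To identify the cycles $W_t$, we use two regularity theorems. Allard's rectifiability theorem [1, 5.5] says that *a stationary varifold whose density is bounded below by a positive constant almost everywhere is rectifiable.* The theorem of Rivière and Tian [24] says that *an integer rectifiable two-cycle in an almost Kähler manifold, whose oriented tangent planes are almost everywhere complex lines, is a $J$-holomorphic curve with positive integer multiplicities.* In dimension four this goes back to Taubes [29].

PROPOSITION 5.3. *For each $t>0$, there is a finite set $\mathcal D_t$ of irreducible curves such that $W_t=\sum_{D\in\mathcal D_t}V_D$.*

*Proof.* Let $u=\Theta^{-1}\mathbf 1_{\{\Theta>t\}}$. By the differentiation theorem for Radon measures, the density of $W_t=uV$ equals $u\Theta$ at $\mu$-almost every point. So $W_t$ has density $1$ almost everywhere with respect to its own weight measure. It is stationary, by Proposition 5.2 and Lemma 4.1.

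By Allard's theorem, $W_t$ is the varifold of a rectifiable set with multiplicity one. Its tangent planes are complex lines, because $W_t$ is a measure on $\mathcal G$. Orient them by $J$. The resulting integer rectifiable current is $\sigma\mapsto\int\sigma(\xi)\,dW_t$, which is closed by Proposition 5.2. By the theorem of Rivière and Tian, it is a sum of irreducible curves, each of multiplicity one. There are finitely many of them, since the total area is finite and monotonicity bounds the area of each curve from below. □

*Proof of Theorem* 1.6. Where $\Theta>0$, we have $\int_0^\infty\Theta^{-1}\mathbf 1_{\{\Theta>t\}}\,dt=1$. Hence
$$V=V_0+\int_0^\infty W_t\,dt.$$
The measures $W_t$ decrease as $t$ increases, and distinct irreducible curves meet in finite sets. So the sets $\mathcal D_t$ decrease as well. Their union is countable, and they are empty for large $t$, because $\Theta$ is bounded. For $D$ in the union, let
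$$m_D=\sup\{t\mid D\in\mathcal D_t\}.$$
Then $V=V_0+\sum_Dm_DV_D$.

Finally, let $V'$ be either $V_0$ or one of the $V_D$. Then $V'$ is bounded above by a constant multiple of $V$, so $\Theta_{V'}$ vanishes wherever $\Theta$ does. The measure $V_0$ is concentrated over that set. Corollary 4.3(b) now gives $[V_0]\cdot[V']\ge0$. □

## 6. Examples

When $b_2^+=1$, the map $f$ of Theorem 1.3 is constant, and $T$ is a component of the positive cone. One might hope that in general some Lorentzian subspace of signature $(1,b_2^-)$ has its whole forward cone in $\overline T$. Our first example shows that this fails.

Let $M$ be a closed, fibered, hyperbolic three-manifold with $n=b_1(M)\ge2$, and let $X=S^1\times M$. Then
$$H^2(X;\mathbb R)=H^1(M;\mathbb R)\oplus H^2(M;\mathbb R),$$
and the square of $(a,b)$ is $2a\cdot b$. The intersection form is even, so $X$ is minimal, and $b_2^\pm=n$. By Friedl and Vidussi [8], the class $(a,b)$ is symplectic exactly when $a\cdot b>0$ and $a$ lies in the open cone over a fibered face of the Thurston norm ball. Since $T$ is connected, it projects into a single such cone $C$. The closure of $C$ contains no line, because the Thurston norm is nondegenerate.

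Suppose that $f$ were constant for some splitting, with value $\alpha$. By convexity, $\overline T$ would contain the forward cone of the Lorentzian space $W=\mathbb R\alpha\oplus H^-$. This space has dimension $n+1$, so it meets the null subspace $H^2(M;\mathbb R)$ in a line. Let $(0,b)$ be a forward vector on that line. Then $W$ projects onto $H^1(M;\mathbb R)$. Any $(a,b')\in W$ with $a\cdot b>0$ enters the forward cone after adding a large multiple of $(0,b)$. Thus $\overline C$ would contain a half-space, and hence a line. So $f$ is not constant for any splitting.

The hypotheses of the theorems are also needed. Suppose that $b_2^+(X)>1$ and that $X$ contains a sphere of square $-1$. Every symplectic form has nonzero area on that sphere (see [29], [14]), so Theorem 1.1(a) fails for any $H^+$ orthogonal to it. Theorem 1.5 fails for $\mathbb CP^2$, where two equal balls fill at most half of the volume [10].

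Finally, Theorem 1.1 turns linear constraints on symplectic classes into quadratic ones. Let $X$ be minimal, and suppose that a class $L$ pairs positively with every form in some deformation class. Then $L\cdot L\ge0$, for otherwise we could choose $H^+$ orthogonal to $L$. When $b_2^+>1$ and $K$ is not torsion, Taubes' inequality $K\cdot[\omega]>0$ allows us to take $L=K$. We recover his theorem that $K\cdot K\ge0$ on a minimal symplectic four-manifold [29].
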